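\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ga}{\mathbb{G}_a}

\title{K-semistable Fano varieties with a dense unipotent orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Fano variety on which a unipotent group acts with a dense orbit is either
rational homogeneous or K-unstable, and that in the second case its $\delta$-invariant is
at most a constant less than $1$ depending only on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Fano variety with klt singularities, and suppose that a unipotent
algebraic group acts on $X$ with a dense orbit. Rational homogeneous spaces $G/P$ carry
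such actions. So do Schubert varieties, and so do the equivariant compactifications of the
vector group $\Ga^n$, whose systematic study was begun by Hassett and Tschinkel
(\cite{HT99}).

The K\"ahler-Einstein problem for these varieties is answered by group theory. A
K\"ahler-Einstein Fano variety has a reductive automorphism group (\cite{Mat57, ABHX20}),
and for vector groups one then applies the following result.

\begin{theorem}[{\cite{AP14}}]\label{AP}
Let $X$ be an equivariant compactification of $\Ga^n$. If $\Aut^0(X)$ is reductive, then
$X$ is rational homogeneous.
\end{theorem}

This argument says nothing about K-semistability, because the automorphism group of a
K-semistable Fano variety need not be reductive. For instance, the smooth prime Fano
threefold of degree $22$ with $\Aut^0\cong\Ga$ is K-semistable (see \cite{ACC23}). Thus
the problem of deciding which Fano varieties with a dense unipotent orbit are K-semistable
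remains. When $X$ is smooth, it asks whether the greatest Ricci lower bound of $X$ equals
$1$ (\cite{CRZ19}).

As far as we know, the problem has been treated only for particular families, by a
computation in each case. For smooth threefolds, the answer can be read off from
\cite{ACC23}. In higher dimensions, Fujita and Delcroix proved the following.

\begin{theorem}[{\cite{Fuj17}, \cite{Del20}}]
Smooth linear sections of $\mathrm{Gr}(2,5)$ of codimension one or two are K-unstable.
Non-homogeneous odd symplectic Grassmannians are K-unstable.
\end{theorem}

The former are equivariant compactifications of vector groups (\cite{FM19}), and the
latter are Schubert varieties (\cite{Mih07}).

Here we solve the problem in every dimension, for every unipotent group, and with
singularities and boundary divisors allowed.

\begin{mainthm*}
Let $(X,\Delta)$ be a log Fano pair of dimension $n\geq1$. Suppose that a unipotent
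subgroup of $\Aut(X,\Delta)$ has a dense orbit in $X$.
\begin{enumerate}
\item The pair $(X,\Delta)$ is K-semistable if and only if $\Delta=0$ and $X$ is rational
homogeneous.
\item There is a constant $c(n)<1$, depending only on $n$, such that $\delta(X)\leq c(n)$
whenever $\Delta=0$ and $X$ is not rational homogeneous.
\end{enumerate}
\end{mainthm*}

\begin{corollary}
\begin{enumerate}
\item A K-semistable Fano variety that is an equivariant compactification of a vector group
is rational homogeneous.
\item Let $X$ be a Schubert variety and let $\Delta$ be supported on its Schubert divisors.
If $(X,\Delta)$ is a K-semistable log Fano pair, then $\Delta=0$ and $X$ is rational
homogeneous.
\end{enumerate}
\end{corollary}

The proof does not give an explicit value of $c(n)$.

\section{K-stability, K-moduli and Frobenius splitting}

We work over $\mathbb{C}$ unless another field is specified. A log Fano pair $(X,\Delta)$
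is a projective klt pair such that $\Delta$ is an effective $\mathbb{Q}$-divisor and
$-(K_X+\Delta)$ is ample. If $m\Delta$ is integral and $m(K_X+\Delta)$ is Cartier, we put
\[
R_m(X,\Delta):=H^0\big(X,-m(K_X+\Delta)\big).
\]
This is naturally a representation of the linear algebraic group $\Aut(X,\Delta)$.

We write $\delta(X,\Delta)$ for the $\delta$-invariant, that is, the infimum of
$A_{X,\Delta}(E)/S_{X,\Delta}(E)$ over the prime divisors $E$ over $X$, where $A$ is the
log discrepancy and $S$ is the expected vanishing order. The pair is K-semistable exactly
when $\delta(X,\Delta)\geq1$, and it is called K-unstable otherwise. We refer to
\cite{Xu25} for these notions.

\begin{theorem}[{\cite{LWX21}, \cite{ABHX20}}]\label{degeneration}
A K-semistable log Fano pair has a special test configuration whose central fiber
$(Y,\Delta_Y)$ is K-polystable. The group $\Aut(Y,\Delta_Y)$ is reductive.
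\end{theorem}

The next theorem is the work of many authors.

\begin{theorem}[{see \cite[Chapters 7 and 8]{Xu25}}]\label{moduli}
Fix $n$, $N$ and $V$. The K-semistable log Fano pairs $(X,\Delta)$ of dimension $n$ and
volume $V$ with $N\Delta$ integral are parametrized by an Artin stack $\mathfrak{X}$ of
finite type with affine diagonal. It has a good moduli space
$\pi\colon\mathfrak{X}\to M$, and its closed points are the K-polystable pairs.
\end{theorem}

If $m>0$ is sufficiently divisible, then $-m(K+\Delta)$ is a relatively ample line bundle
on the universal family. By Kawamata--Viehweg vanishing and base change, its direct image
is a vector bundle $\mathcal{R}_m$ on $\mathfrak{X}$ whose fiber at $(X,\Delta)$ is the
representation $R_m(X,\Delta)$.

We use Luna's slice theorem in the form proved by Alper, Hall and Rydh.

\begin{theorem}[{\cite[Theorem 4.12]{AHR20}}]\label{slice}
Let $\pi\colon\mathfrak{X}\to M$ be a good moduli space of an Artin stack of finite type
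with affine diagonal. Let $y$ be a closed point of $\mathfrak{X}$ with stabilizer $G$. Then
there are an affine $G$-scheme $\Spec A$ and an \'etale neighborhood $\Spec A^G\to M$ of
$\pi(y)$ such that
\[
[\Spec A/G]\cong\mathfrak{X}\times_M\Spec A^G
\]
over $\Spec A^G$.
\end{theorem}

Jiang's boundedness theorem and the constructibility theorem of Blum, Liu and Xu combine
to give the following statement.

\begin{theorem}[{\cite{Jia20}, \cite{BLX22}; see \cite[Chapter 7]{Xu25}}]\label{finite}
Fix $n$ and $\epsilon>0$. The $n$-dimensional klt Fano varieties $X$ with
$(-K_X)^n\geq\epsilon$ and $\delta(X)\geq\epsilon$ form a bounded family, and
$\min\{\delta(X),1\}$ takes only finitely many values on them.
\end{theorem}

We will bound the volume by reduction modulo $p$. Let $X$ be a normal variety over a
perfect field of characteristic $p>0$, let $F$ be the Frobenius morphism, and let $D$ be
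an effective integral divisor. Duality gives
\begin{equation}\label{duality}
\mathrm{Hom}\big(F_*\mathcal{O}_X(D),\mathcal{O}_X\big)\cong H^0\big(X,(1-p)K_X-D\big).
\end{equation}
Suppose that $X\setminus D$ contains an open subset $\mathbb{A}^n$ with coordinates
$y_1,\ldots,y_n$, and put $dy=dy_1\wedge\cdots\wedge dy_n$. On this subset, a section
$f\,(dy)^{1-p}$ corresponds to the map $g\mapsto\mathrm{Tr}(fg)$. Here $\mathrm{Tr}$ is the
$p^{-1}$-linear map given by
\begin{equation}\label{trace}
\mathrm{Tr}(y_1^{a_1}\cdots y_n^{a_n})=
\begin{cases}
\prod_i y_i^{(a_i+1)/p-1} & \text{if $a_i\equiv-1 \pmod p$ for all $i$,}\\
0 & \text{otherwise}
\end{cases}
\end{equation}
(see \cite[Section 1.3]{BK05}).

\begin{theorem}[{\cite[Theorem 1.2]{SS10}}]\label{Fregular}
Spread out a complex log Fano pair $(X,\Delta)$ over a finitely generated subring of
$\mathbb{C}$. Over a dense open subset of the base, the closed fibers $(X_k,\Delta_k)$ are
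globally $F$-regular. In particular, for each of them there is $e\geq1$ such that
\[
\mathcal{O}_{X_k}\longrightarrow
F^e_*\mathcal{O}_{X_k}\big(\lceil(p^e-1)\Delta_k\rceil\big)
\]
splits, where $p$ is the characteristic of the residue field $k$.
\end{theorem}

\section{Log Fano pairs with a dense unipotent orbit}

We derive the Main Theorem from two results. For a K-polystable pair, Matsushima's theorem
says that the representations $R_m(X,\Delta)$ are semisimple. The first result is what
survives of this for K-semistable pairs.

\begin{theorem}\label{thm1}
Let $(X,\Delta)$ be a K-semistable log Fano pair. Then one of the following holds.
\begin{enumerate}
\item The divisor $\Delta$ is zero and $X$ is rational homogeneous.
\item There is a positive integer $r$ such that, for every $k\geq1$, the space
$R_{kr}(X,\Delta)$ is a direct sum of at least $k+1$ nonzero subrepresentations of
$\Aut^0(X,\Delta)$.
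\end{enumerate}
\end{theorem}

The second result involves no stability assumption.

\begin{theorem}\label{thm2}
Let $(X,\Delta)$ be a log Fano pair of dimension $n\geq1$. If a unipotent subgroup of
$\Aut(X,\Delta)$ has a dense orbit in $X$, then
\[
(-K_X-\Delta)^n>n!.
\]
\end{theorem}

This bound is optimal. The product of $n$ copies of the pair
$(\mathbb{P}^1,(1-\epsilon)\infty)$ has a dense orbit of $\Ga^n$ and volume
$(1+\epsilon)^n\,n!$.

\begin{proof}[Proof of the Main Theorem]
Let $U$ be the given unipotent group. A rational homogeneous space is K\"ahler-Einstein,
and hence K-semistable.

Conversely, let $(X,\Delta)$ be K-semistable. The ratio of two nonzero $U$-invariant
elements of $R_m(X,\Delta)$ is a $U$-invariant rational function. It is constant because
$U$ has a dense orbit. Therefore
\[
\dim R_m(X,\Delta)^U\leq1.
\]
The group $U$ is connected, and it fixes a nonzero vector in each of its nonzero
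representations. So alternative (2) of Theorem~\ref{thm1} would give
$\dim R_r(X,\Delta)^U\geq2$. Thus alternative (1) holds, which proves the first part.

Now let $\Delta=0$ and suppose that $X$ is not rational homogeneous. By the first part,
$\delta(X)<1$. By Theorem~\ref{thm2}, $(-K_X)^n>1$. Theorem~\ref{finite} shows that, as $X$
varies with $n$ fixed, $\delta(X)$ takes only finitely many values in $[\frac12,1)$. We let
$c(n)$ be the largest of these values and $\frac12$.
\end{proof}

The same argument works with any $\epsilon>0$ in place of $\frac12$. Hence the
$\delta$-invariants of $n$-dimensional Fano varieties with a dense unipotent orbit can
accumulate only at $0$. For $n\geq2$ they do accumulate there, since
$\delta(\mathbb{P}(1,\ldots,1,a))=\frac{n+1}{n+a}$.

The hypothesis on the orbit cannot be relaxed. The blowup of $\mathbb{P}^3$ along two
disjoint lines is K-polystable (see \cite{ACC23}) and is not homogeneous. A torus acts on
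it with a dense orbit, and $\Ga^2$ acts on it with general orbits of codimension one.

\section{Proofs}

\subsection{Proof of Theorem~\ref{thm1}}

Let $(Y,\Delta_Y)$ be the K-polystable degeneration of $(X,\Delta)$ given by
Theorem~\ref{degeneration}, and put $G=\Aut(Y,\Delta_Y)$. We first compare the two
anticanonical rings as representations.

\begin{lemma}\label{restriction}
There is an embedding of algebraic groups $\Aut(X,\Delta)\hookrightarrow G$ such that, for
every sufficiently divisible $m>0$, the representation $R_m(X,\Delta)$ is isomorphic to the
restriction of $R_m(Y,\Delta_Y)$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be the points of the stack $\mathfrak{X}$ in Theorem~\ref{moduli} defined
by $(X,\Delta)$ and $(Y,\Delta_Y)$. The point $y$ is closed and lies in the closure of $x$,
so $\pi(x)=\pi(y)$. Apply Theorem~\ref{slice} at $y$. Let $Z$ be the fiber of
$\Spec A\to\Spec A^G$ over a point lying above $\pi(y)$. Then $Z$ is an affine $G$-scheme of
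finite type with exactly one closed orbit, and
\[
[Z/G]\cong\pi^{-1}(\pi(y)).
\]

The closed orbit corresponds to $y$. The stabilizer of one of its points is a closed
subgroup of $G$ isomorphic to $G$, so it equals $G$. Hence the closed orbit is a fixed point
$z_0$. From now on we identify $G$ with $\Aut(Y,\Delta_Y)$ through the isomorphism of stacks
above. Let $z\in Z$ be a point corresponding to $x$. The same isomorphism identifies its
stabilizer $G_z\subset G$ with $\Aut(X,\Delta)$. This is the required embedding.

The bundle $\mathcal{R}_m$ pulls back to a $G$-equivariant vector bundle $\mathcal{E}$ on
$Z$. Its fibers at $z_0$ and $z$ are the $G$-module $R_m(Y,\Delta_Y)$ and the $G_z$-module
$R_m(X,\Delta)$, respectively. Since $Z$ is affine, the evaluation map
$H^0(Z,\mathcal{E})\to\mathcal{E}|_{z_0}$ is a surjection of rational $G$-modules. It has a
$G$-equivariant section because $G$ is reductive. We obtain a $G$-equivariant map of vector
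bundles
\[
\varphi\colon R_m(Y,\Delta_Y)\otimes\mathcal{O}_Z\longrightarrow\mathcal{E}
\]
that is an isomorphism at $z_0$.

The locus where $\varphi$ is not an isomorphism is closed and $G$-stable. If it were
nonempty, it would contain a closed orbit, and so it would contain $z_0$. Therefore
$\varphi$ is an isomorphism. Its fiber at $z$ is an isomorphism of $G_z$-modules from
$R_m(Y,\Delta_Y)$ to $R_m(X,\Delta)$.
\end{proof}

\begin{lemma}\label{nontransitive}
Suppose that $G^0$ does not act transitively on $Y$. Then, for every sufficiently large and
divisible $r$ and every $k\geq1$, the space $R_{kr}(Y,\Delta_Y)$ is a direct sum of at least
$k+1$ irreducible $G^0$-modules.
\end{lemma}

\begin{proof}
Choose a closed $G^0$-orbit $O\subsetneq Y$. On the normalized blowup of $Y$ along $O$,
choose an irreducible component $E$ of the preimage of $O$. It is a prime divisor, and it is
$G^0$-stable because $G^0$ is connected. Thus $v=\mathrm{ord}_E$ is a $G^0$-invariant
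valuation whose center is contained in $O$.

If $r$ is sufficiently large and divisible, then $R_r(Y,\Delta_Y)$ has no base points and
contains a nonzero section $s_1$ vanishing on $O$. In particular, it also contains a section
$s_0$ such that $v(s_0)=0<v(s_1)$. Consider the $G^0$-submodules
\[
W_j=\{s\in R_{kr}(Y,\Delta_Y)\mid v(s)\geq j\,v(s_1)\}.
\]
For $0\leq j\leq k$, the section $s_0^{k-j}s_1^j$ belongs to $W_j\setminus W_{j+1}$. Hence
$R_{kr}(Y,\Delta_Y)$ has length at least $k+1$ as a $G^0$-module. It is semisimple since
$G^0$ is reductive.
\end{proof}

\begin{lemma}\label{transitive}
Suppose that $G^0$ acts transitively on $Y$. Then $\Delta=0$ and $X$ is rational
homogeneous.
\end{lemma}

\begin{proof}
The variety $Y$ is projective and homogeneous under a connected linear algebraic group, so
it is rational homogeneous. The support of $\Delta_Y$ is a proper $G^0$-stable closed
subset, so $\Delta_Y=0$.

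Let $\mathcal{X}\to\mathbb{A}^1$ be the test configuration with central fiber $Y$. If
$\Delta$ had a component $D$, then the closure of $D\times(\mathbb{A}^1\setminus\{0\})$ in
$\mathcal{X}$ would meet $Y$ in a nonzero divisor contained in the support of $\Delta_Y$.
Hence $\Delta=0$.

The morphism $\mathcal{X}\to\mathbb{A}^1$ is flat and proper with smooth central fiber, so
it is smooth over a neighborhood of $0$. We have $H^1(Y,T_Y)=0$ by \cite{Bot57}. Hence all
fibers close to $Y$ are isomorphic to $Y$, and $X\cong Y$.
\end{proof}

If $G^0$ is transitive on $Y$, then Lemma~\ref{transitive} gives alternative (1) of
Theorem~\ref{thm1}. Otherwise, we restrict the decomposition in Lemma~\ref{nontransitive} to
the subgroup $\Aut^0(X,\Delta)\subset G^0$. By Lemma~\ref{restriction}, this gives
alternative (2). Theorem~\ref{thm1} is proved.

\subsection{Proof of Theorem~\ref{thm2}}

We will show that the derivatives of a single Frobenius splitting span a space of dimension
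at least $p^n$. The model for this is the Steinberg module of a complete flag variety, which
has dimension $p^n$ and whose relation to Frobenius splittings is classical (see
\cite[Chapter 2]{BK05}).

We write $\partial_i=\partial/\partial y_i$. The first lemma is the standard triangular form
of a unipotent action.

\begin{lemma}\label{coordinates}
Let a unipotent group $U$ act transitively on a variety $O$ of dimension $n$. Then there are
an isomorphism $O\cong\mathbb{A}^n$ and elements of $\mathrm{Lie}(U)$ that induce vector
fields of the form
\begin{equation}\label{triangular}
\xi_i=\partial_i+\sum_{j>i}q_{ij}(y_1,\ldots,y_{j-1})\,\partial_j,
\qquad 1\leq i\leq n,
\end{equation}
where the $q_{ij}$ are polynomials.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Replacing $U$ by a quotient, we may
assume that it acts faithfully. Its center contains a subgroup $C\cong\Ga$. A central
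element that fixes one point of $O$ fixes all of them, so $C$ acts freely.

Write $O=U/S$. Then $O\to O'=U/SC$ is a principal $C$-bundle. By induction
$O'\cong\mathbb{A}^{n-1}$, so this bundle is trivial. We thus obtain a last coordinate $y_n$
in which $C$ acts by translations, and we take $\xi_n=\partial_n$.

Each vector field induced by $\mathrm{Lie}(U)$ commutes with $\partial_n$. Its coefficients
are therefore independent of $y_n$, and it projects to the corresponding vector field on
$O'$. Hence the $n-1$ elements chosen for $O'$ induce vector fields of the form
\eqref{triangular} on $O$.
\end{proof}

\begin{lemma}\label{dimension}
Let $k$ be a field of characteristic $p>0$, and let $\xi_1,\ldots,\xi_n$ be derivations of
$k[y_1,\ldots,y_n]$ of the form \eqref{triangular}. Let $V$ be a finite-dimensional space of
polynomials that is stable under every $\xi_i$. If
$\partial_1^{p-1}\cdots\partial_n^{p-1}V\neq0$, then $\dim V\geq p^n$.
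\end{lemma}

\begin{proof}
Put $V_n=V$ and $V_{i-1}=\partial_i^{p-1}V_i$. We claim that $V_i$ is annihilated by
$\partial_{i+1},\ldots,\partial_n$ and is stable under $\xi_1,\ldots,\xi_i$. This is true
for $i=n$.

Assume the claim for some $i\geq1$. For $l\leq i$, the derivation $\xi_l$ acts on $V_i$ as
\[
\eta_l=\partial_l+\sum_{l<j\leq i}q_{lj}\,\partial_j.
\]
In particular, $\eta_i=\partial_i$ preserves $V_i$, so $V_{i-1}\subset V_i$. The
coefficients of $\eta_l$ involve only $y_1,\ldots,y_{i-1}$. Hence $\eta_l$ commutes with
$\partial_i$ and preserves $V_{i-1}$. Finally, $\partial_iV_{i-1}=0$ because
$\partial_i^p=0$. This proves the claim for $i-1$.

The endomorphism $\partial_i$ of $V_i$ satisfies $\partial_i^p=0$, so it has exactly
$\dim V_{i-1}$ Jordan blocks of size $p$. Therefore $\dim V_i\geq p\dim V_{i-1}$. Since
$V_0\neq0$, we get $\dim V\geq p^n$.
\end{proof}

\begin{lemma}\label{weak}
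Under the assumptions of Theorem~\ref{thm2}, we have $(-K_X-\Delta)^n\geq n!$.
\end{lemma}

\begin{proof}
Put $L=-(K_X+\Delta)$, and fix $r>0$ such that $r\Delta$ is integral and $rL$ is Cartier.
The dense orbit is disjoint from the support of $\Delta$. We identify it with $\mathbb{A}^n$
by Lemma~\ref{coordinates}. The vector fields $\xi_1,\ldots,\xi_n$ in \eqref{triangular} are
derivations of $\mathcal{O}_X$. They preserve the ideal of each component of $\Delta$,
because the unipotent group is connected.

Spread out $X$, the components of $\Delta$, the line bundle $\mathcal{O}_X(rL)$, the open
subset $\mathbb{A}^n$ and the derivations $\xi_i$ over a finitely generated subring $B$ of
$\mathbb{C}$. After localizing $B$, we may assume the following:
\begin{itemize}
\item the model is flat and projective, with geometrically integral and normal fibers;
\item the line bundle is relatively ample, and it restricts to
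$\mathcal{O}(-r(K_{X_k}+\Delta_k))$ on each fiber;
\item on each fiber, the $\xi_i$ preserve the ideal of the divisor $r\Delta_k$, and this
divisor is disjoint from $\mathbb{A}^n_k$;
\item the conclusion of Theorem~\ref{Fregular} holds on each closed fiber.
\end{itemize}
Every sufficiently large prime is the residue characteristic of a closed point of $\Spec B$.
Take such a prime $p$ with $p\equiv1\pmod r$, take a closed fiber $(X_k,\Delta_k)$ of
characteristic $p$, and put
\[
V=H^0\big(X_k,(1-p)(K_{X_k}+\Delta_k)\big).
\]
By flatness and relative Serre vanishing, for large $p$ the dimension of $V$ is given by the
Hilbert polynomial of $(X,rL)$. Thus
\begin{equation}\label{hilbert}
\dim V=\frac{L^n}{n!}\,p^n+O(p^{n-1}),
\end{equation}
where the implied constant does not depend on $p$ or on the fiber.

Writing sections on $\mathbb{A}^n_k$ as $f\,(dy)^{1-p}$, we regard $V$ as a space of
polynomials. On the smooth locus of $X_k$, the Lie derivative along $\xi_i$ acts on
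$\omega^{1-p}$ and preserves the subsheaf of sections vanishing on $(p-1)\Delta_k$. Since
$X_k$ is normal, it acts on $V$. The vector fields \eqref{triangular} have divergence zero,
so this action is $f\mapsto\xi_i(f)$. Hence $V$ is stable under every $\xi_i$.

Since $p^{e-1}(p-1)\leq p^e-1$, the split map in Theorem~\ref{Fregular} factors through
\[
\mathcal{O}_{X_k}\longrightarrow F_*\mathcal{O}_{X_k}\big((p-1)\Delta_k\big).
\]
So this map splits as well. By \eqref{duality}, there is $f\in V$ with $\mathrm{Tr}(f)=1$.
By \eqref{trace}, $f$ contains a monomial all of whose exponents are congruent to $-1$
modulo $p$. The operator $\partial_1^{p-1}\cdots\partial_n^{p-1}$ sends distinct monomials
of this kind to nonzero multiples of distinct monomials, and it annihilates all other
monomials. Therefore it does not annihilate $f$.

Lemma~\ref{dimension} now gives $\dim V\geq p^n$. By Dirichlet's theorem, $p$ may be taken
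arbitrarily large. Comparing with \eqref{hilbert}, we obtain $L^n\geq n!$.
\end{proof}

It remains to make the inequality strict. Let $U$ be the given unipotent group, and choose
$m$ with $R_m(X,\Delta)\neq0$. This space contains a nonzero $U$-invariant section; let $D$
be its divisor. For a small rational number $\epsilon>0$, the pair
$(X,\Delta+\frac{\epsilon}{m}D)$ is klt and $U$-invariant, and
\[
-\Big(K_X+\Delta+\frac{\epsilon}{m}D\Big)\sim_{\mathbb{Q}}-(1-\epsilon)(K_X+\Delta)
\]
is ample. Applying Lemma~\ref{weak} to this pair, we get
$(1-\epsilon)^n(-K_X-\Delta)^n\geq n!$. This proves Theorem~\ref{thm2}.

\end{document}
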